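\documentclass[11pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\PT}{\mathcal P(\mathbb T)}
\newcommand{\orho}{\overline\rho}
\newcommand{\oh}{\overline h}
\newcommand{\oW}{\overline W}
\newcommand{\ov}{\overline v}
\newcommand{\artanh}{\operatorname{artanh}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\setlist{noitemsep}

\begin{document}

\title{Charges on a circle: the sharp Erd\H os--Tur\'an inequality\\ for the logarithmic height, and Chui's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
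\maketitle

\begin{abstract}
We solve two $L^1$ minimisation problems for charges on the unit circle. In the first one, the $L^1$ norm of the logarithmic potential is minimised for a prescribed discrepancy. We find the minimiser for every value of the discrepancy. This determines the best constant in the Erd\H os--Tur\'an inequality in the form of Mignotte and Soundararajan: it equals $1.7593\ldots$, and it improves to $1.6864\ldots$ in the limit of small height. The best bound previously known to us is $4/\sqrt\pi=2.2567\ldots$. In the second problem, the mean strength of the field in the disc is minimised for a prescribed number of charges. We show that equally spaced charges are the only minimisers, which proves a conjecture of Chui from 1971.
\end{abstract}

\section{Introduction}
\label{s:intro}

Let $\PT$ be the set of probability measures on $\T=\R/2\pi\mathbb Z$, which we identify with the boundary of the open unit disc $B\subset\C$. A charge distribution $\rho\in\PT$ generates a potential on $\T$ and a field in $B$, given by
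\begin{equation}\label{hf}
 h_\rho:=V*\rho,\qquad V(t):=-\log\Big|2\sin\frac t2\Big|,\qquad
 f_\rho(z):=\int_\T\frac{d\rho(s)}{z-e^{is}} .
\end{equation}
We study the minimisation of
\begin{equation}\label{EF}
 E(\rho):=\frac1{4\pi}\int_\T|h_\rho|\,dt
 \qquad\text{and}\qquad
 F(\rho):=\int_B|f_\rho|\,dA,
\end{equation}
where $dA$ is the area measure. Both functionals vanish at the uniform distribution, and the question is how small they can be when $\rho$ is kept away from it. For $E$ we prescribe the discrepancy
\begin{equation}\label{D}
 D(\rho):=\max\Big\{\rho(I)-\frac{|I|}{2\pi}:\ I\subset\T\text{ a closed arc or a point}\Big\},
\end{equation}
and for $F$ we prescribe the number of atoms of $\rho$. In both cases we determine all minimisers (Theorems \ref{t:E} and \ref{t:F}).

In their work on interaction energies on the line, Kimura and van Meurs \cite{KvM} observe that the convexity of the kernel away from $0$ makes the potential convex on every gap of the support. In our setting this reads
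\begin{equation}\label{convex}
 h_\rho''=V''*\rho>0\quad\text{on }\T\setminus\supp\rho,\qquad V''(t)=\frac1{4\sin^2(t/2)} .
\end{equation}
They use it to replace the constrained minimisation problem by an integral equation on an interval, which they then invert explicitly. We use their observation in two lemmas. For $E$, \eqref{convex} fixes the sign pattern of the optimal potential. For $F$, \eqref{convex} gives one way to locate all points at which $zf_\rho(z)$ takes a given value.

We first describe the questions which lead to \eqref{EF}. We then state the results for $E$ (Case 1) and for $F$ (Case 2), and close the introduction with a discussion.

\subsection{Applications}
\label{ss:appl}

Let $P(z)=\sum_{k=0}^Na_kz^k$ with $N\geq1$ and $a_0a_N\ne0$, and let $\rho_P\in\PT$ be the empirical measure of the arguments of its zeros. The angular discrepancy and the logarithmic height of $P$ are
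\[
 \mathcal D(P):=N\,D(\rho_P),\qquad
 \mathcal H(P):=\frac1{2\pi}\int_\T\log^+\frac{|P(e^{it})|}{\sqrt{|a_0a_N|}}\,dt .
\]
Erd\H os and Tur\'an \cite{ET} proved that $\mathcal D(P)\le16\sqrt{N\log M(P)}$, where $M(P)$ is the maximum of $|P|/\sqrt{|a_0a_N|}$ on the circle. Ganelius \cite{Ga} lowered the constant to $\sqrt{2\pi/G}$, with $G$ Catalan's constant. Mignotte \cite{Mi} showed that $\log M(P)$ may be replaced by the smaller quantity $\mathcal H(P)$, that is,
\begin{equation}\label{ET}
 \mathcal D(P)\le C\sqrt{N\,\mathcal H(P)} .
\end{equation}
Soundararajan \cite{So} obtained \eqref{ET} with $C=8/\pi$. Carneiro et al.\ \cite{C+} improved this to $C=4/\sqrt\pi$ by solving the Fourier extremal problem behind his proof, and they noted that $P=(z-1)^N$ forces $C\ge1.7593\ldots$. For the inequality with $\log M(P)$, Shu and Wang \cite{SW} proved that the best constant is $\sqrt2$, which matches the examples of Amoroso and Mignotte \cite{AM}. That result gives no upper bound on the constant in \eqref{ET}.

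The functional $F$ goes back to Chui \cite{Ch}. He conjectured that, among all $z_1,\dots,z_N\in\partial B$, the integral
\begin{equation}\label{Chui}
 \int_B\Big|\sum_{k=1}^N\frac1{z-z_k}\Big|\,dA(z)
\end{equation}
is minimal for equally spaced points. Newman \cite{Ne} proved that \eqref{Chui} is at least $\pi/18$. Abakumov, Borichev and Fedorovskiy \cite{ABF} proved the analogue of the conjecture for a class of weighted $L^2$ norms, which includes the weights $(1-|z|^2)^\alpha$ with $0<\alpha\le1$. Such a squared norm is a pair interaction energy, whereas \eqref{Chui} is not.

To the best of our knowledge, the following questions have remained open:
\begin{itemize}
 \item[(A1)] the best constant in \eqref{ET};
 \item[(A2)] the best bound on $\mathcal D(P)/N$ in terms of $\mathcal H(P)/N$, in particular when $\mathcal H(P)/N$ is small, which is the regime of equidistribution;
 \item[(A3)] Chui's conjecture.
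\end{itemize}
In Section \ref{s:appl} we deduce the answers to all three from Theorems \ref{t:E} and \ref{t:F}.

\subsection{Case 1: prescribed discrepancy}

\begin{prob}[Minimal potential]\label{p:E}
Given $0<\gamma\le1$, minimise $E$ over all $\rho\in\PT$ with $D(\rho)\ge\gamma$.
\end{prob}

\emph{The candidate for the minimiser}. For $0<\gamma<1$, let $\tau>0$ be the unique solution of $\log\cosh\tau=\gamma\tau$, and set
\begin{equation}\label{par}
 b:=\sinh\tau,\qquad c:=\cosh\tau,\qquad t_2:=2\arctan b,\qquad S:=\{t_2\le|t|\le\pi\}.
\end{equation}
Since $\log\cosh$ is strictly convex, $\gamma<\tanh\tau=b/c$. The candidate consists of an atom and a density on the opposite arc $S$:
\begin{equation}\label{orho}
 \orho_\gamma:=\gamma\,\delta_0+\frac1{2\pi}\Big[\frac\gamma b\,q(t)+\Big(1-\frac{\gamma c}b\Big)\frac c{q(t)}\Big]\mathbf 1_S(t)\,dt,
 \qquad q(t):=\sqrt{1-b^2\cot^2\tfrac t2}.
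\end{equation}
We set $\orho_1:=\delta_0$ and $e(\gamma):=E(\orho_\gamma)$. We further need the constants
\[
 c_1:=\frac1\pi\sum_{k=1}^\infty\frac{\sin(k\pi/3)}{k^2}=0.32306\ldots,\qquad
 c_0:=\frac4\pi\,w_0\sqrt{1-w_0^2}=0.35162\ldots,
\]
where $w_0=0.95750\ldots$ is the positive solution of $\artanh w=2w$.

\begin{thm}[The minimiser in Case 1]\label{t:E}
For every $0<\gamma\le1$, the solutions of Problem \ref{p:E} are precisely the rotations of $\orho_\gamma$, and $D(\orho_\gamma)=\gamma$. For $\gamma<1$ the minimal value is
\begin{equation}\label{e}
 e(\gamma)=\frac{2b}\pi\int_0^1\Big(\gamma\artanh\sqrt{1-x^2}-\artanh\big(\tfrac bc\sqrt{1-x^2}\big)\Big)_+\frac{dx}{1+b^2x^2}.
\end{equation}
The function $e$ is strictly increasing and $e(\gamma)/\gamma^2$ is strictly decreasing on $(0,1]$, with
\[
 \lim_{\gamma\downarrow0}\frac{e(\gamma)}{\gamma^2}=c_0\qquad\text{and}\qquad e(1)=c_1 .
\]
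In particular, $E(\rho)\ge c_1D(\rho)^2$ for all $\rho\in\PT$.
\end{thm}

\emph{Outline of the proof of Theorem \ref{t:E}}. First, we reduce to even measures. For these, $\pi E(\rho)$ bounds the oscillation of the primitive $W$ of $h_\rho$. The function $W$ extends harmonically to the half-disc, and its normal derivative measures the excess of charge in $[-t,t]$.

Second, we invert this relation on an arc. The inversion formula has a positive kernel, and its remainder is an average of $W$. Hence any lower bound on the excess of charge yields a lower bound on $E$.

Third, we show that $\orho_\gamma$ solves the weakly singular integral equation
\begin{equation}\label{IE}
 V*\rho=0\quad\text{a.e.\ on }S .
\end{equation}
By \eqref{convex}, its potential changes sign exactly once in each gap. This is what makes the lower bound an equality for $\orho_\gamma$.

Fourth, we show that $E$ is strictly larger if the maximum in \eqref{D} is attained on an arc of positive length. We treat short and long arcs separately.

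\subsection{Case 2: prescribed number of charges}

Let $\mathcal P_N\subset\PT$ be the set of measures supported on at most $N$ points. The masses of these points need not be equal. Let $\rho_N\in\mathcal P_N$ be the uniform measure on the $N$-th roots of unity, so that $f_{\rho_N}(z)=z^{N-1}/(z^N-1)$.

\begin{prob}[Minimal field]\label{p:F}
Given $N\ge1$, minimise $F$ over $\mathcal P_N$.
\end{prob}

\begin{thm}[The minimiser in Case 2: short version]\label{t:F}
For every $N\ge1$, the solutions of Problem \ref{p:F} are precisely the rotations of $\rho_N$.
\end{thm}

\emph{Comments on Theorem \ref{t:F}}. The extended version, Theorem \ref{t:F:ext}, shows that $\rho_N$ minimises every $L^p$ mean of the field on every circle $|z|=r<1$, and it gives a formula for $F(\rho)-F(\rho_N)$. The proof expresses these means in terms of the moduli of the solutions of $zf_\rho(z)=\xi$. The product of these moduli does not depend on $\rho$, and for $\rho_N$ they are all equal.

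\subsection{Discussion}

\textit{Origin of the tools}. Besides \cite{KvM}, we borrow the following ideas. Passing to a primitive of the potential and comparing it with harmonic functions on sectors is modelled on Baernstein's star function \cite{Ba}. The reduction from polynomials to charges on the circle is Schur's; see \cite{So}. Shu and Wang \cite{SW} treat the Erd\H os--Tur\'an inequality as an energy minimisation problem, and measures which consist of an atom and a density on an arc appear there and in \cite{AM}. In Case 2, the averaging of Jensen's formula over the target value is Cartan's identity \cite[Chap.~1]{Ha}, and the resulting inequality is a reverse form of Littlewood's subordination principle. That argument is short and classical in nature, but we know of no earlier application of it to \eqref{Chui}.
\smallskip

\textit{Comparison with the maximum norm}. The constant $\sqrt2$ of \cite{SW} is approached as the discrepancy tends to $0$. For the logarithmic height, the worst case is at the opposite end, $\gamma=1$. This is why (A1) and (A2) lead to different constants.
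\smallskip

\textit{Limitations}. Both proofs use complex analysis. We do not treat the Riesz kernels of \cite{KvM}, charges in the interior of $B$, or spheres of higher dimension.
\smallskip

Section \ref{s:prel} fixes the notation and recalls classical results. Section \ref{s:W} contains the inversion formula, and Section \ref{s:orho} the analysis of $\orho_\gamma$. We prove Theorem \ref{t:E} in Section \ref{s:pf} and the extended version of Theorem \ref{t:F} in Section \ref{s:F}. Section \ref{s:appl} answers (A1)--(A3). Appendix \ref{app} verifies two numerical inequalities.

\section{Preliminaries}
\label{s:prel}

We use the following symbols.

\begin{center}
\begin{tabular}{lll}
$a_+$, $a_-$ & $\max\{a,0\}$, $\max\{-a,0\}$ & \\
$B^+$ & the open upper half of $B$ & \\
$\Cl$ & Clausen's function; $\Cl(t)=\sum_{k\ge1}k^{-2}\sin kt=\int_0^tV$ & \\
$K^\beta_s$ & kernel of the inversion formula & \eqref{K} \\
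$m$ & uniform probability measure on $\T$ & \\
$\check\rho$ & image of $\rho$ under $t\mapsto-t$ & \\
$v$, $W$ & excess of charge, primitive of $h_\rho$ & \eqref{vW}
\end{tabular}
\end{center}

The Fourier series of $V$ is $\sum_{k\ge1}k^{-1}\cos kt$. Hence $h_\rho$ has mean zero, and
\begin{equation}\label{Epm}
 E(\rho)=\int_\T(h_\rho)_+\,dm=\int_\T(h_\rho)_-\,dm .
\end{equation}
The maximum in \eqref{D} is attained by upper semi-continuity. By passing to complements, we have $|\rho(I)-m(I)|\le D(\rho)$ for every arc $I$. Both $E$ and $D$ are convex and invariant under rotations and reflections, and
\begin{equation}\label{mix}
 E\big(a\rho+(1-a)m\big)=aE(\rho),\qquad D\big(a\rho+(1-a)m\big)=aD(\rho),\qquad0\le a\le1 .
\end{equation}
Moreover, $E$ is continuous under weak convergence, because $V$ can be approximated in $L^1$ by trigonometric polynomials.

We rely on two textbook results; see, e.g., \cite{Du}.

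\begin{prop}[Herglotz representation]\label{p:Her}
Let $\Psi$ be holomorphic in $B$ with $\Re\Psi>0$ and $\Psi(0)=1$. Then there is a unique $\rho\in\PT$ such that
\[
 \Psi(z)=\int_\T\frac{1+ze^{-is}}{1-ze^{-is}}\,d\rho(s).
\]
It satisfies $\rho(\{t\})=\lim_{r\uparrow1}\frac{1-r}2\Psi(re^{it})$, and $d\rho=\Re\Psi\,dm$ on any open arc to which $\Psi$ extends continuously.
\end{prop}

\begin{prop}[Jensen's formula]\label{p:Jen}
Let $\varphi$ be holomorphic in $B$ with $\varphi(0)=1$ and with zeros $z_j$, repeated according to multiplicity. Then, for $0<r<1$,
\[
 \int_\T\log|\varphi(re^{it})|\,dm(t)=\sum_j\log^+\frac r{|z_j|}.
\]
In particular, $\int_\T\log|1-ae^{it}|\,dm(t)=\log^+|a|$ for all $a\in\C$.
\end{prop}

\section{The primitive of the potential}
\label{s:W}

Throughout this section $\rho\in\PT$ is even. With $\widehat\rho_k:=\int\cos ks\,d\rho(s)$ we set
\begin{equation}\label{vW}
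 v(t):=\pi\rho([-t,t])-t\quad(0<t<\pi),\qquad
 W(re^{it}):=\sum_{k=1}^\infty\widehat\rho_k\,\frac{r^k\sin kt}{k^2}.
\end{equation}
We extend $v$ to an odd function on $\T$, and we write $W(t)$ for $W(e^{it})$.

\begin{lem}[Properties of $W$]\label{l:W}
The function $W$ is harmonic in $B$, continuous on $\overline B$, and zero on the real diameter. Moreover,
\begin{enumerate}[label=(\roman*)]
 \item $W(t)=\int_0^th_\rho$;
 \item $r\partial_rW$ is bounded, and converges to $v(t)/2$ as $r\uparrow1$ for a.e.\ $t$;
 \item $\pi E(\rho)\ge\max_{\overline{B^+}}W-\min_{\overline{B^+}}W$.
\end{enumerate}
\end{lem}

\begin{proof}
The first sentence and (i) follow from the Fourier series. For $0<t<\pi$, the sum $\sum_kk^{-1}\cos ks\sin kt$ equals $(\pi-t)/2$ if $|s|<t$ and $-t/2$ if $t<|s|\le\pi$. Integrating against $d\rho(s)$, we find that $r\partial_rW$ is the Poisson integral of $v/2$, which gives (ii).

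By the maximum principle, both extrema in (iii) are attained on the closed upper semicircle. By (i) and \eqref{Epm}, two values of $W$ on it differ by at most $\int_0^\pi(h_\rho)_+=\int_0^\pi(h_\rho)_-=\pi E(\rho)$.
\end{proof}

Next we recover $W$ from the values of $v$ on an arc. For $0<s<\beta\le\pi$ and $0\le t<\beta$ we set
\begin{equation}\label{K}
 K_s^\beta(t):=\frac1{2\pi}\log\Big|\frac{\eta(s)+\eta(t)}{\eta(s)-\eta(t)}\Big|,\qquad
 \eta(t):=\frac{\tan\frac t2}{\sqrt{1-\cot^2\frac\beta2\,\tan^2\frac t2}} .
\end{equation}
This kernel is positive and integrable on $(0,\beta)$. On $[0,s)$ it equals $\frac1\pi\artanh(\eta(t)/\eta(s))$, which is a composition of increasing convex functions. Therefore
\begin{equation}\label{Kconv}
 K_s^\beta\text{ is convex on }[0,s),\quad\text{and}\quad K^\beta_s(0)=0 .
\end{equation}

\begin{lem}[Inversion on an arc]\label{l:inv}
Let $0<s<\beta\le\pi$, and let $\theta\ge0$ and $\lambda>0$ satisfy $\theta+\lambda\pi\le\pi$. Set
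\[
 \Sigma:=\{re^{it}:0<r<1,\ \theta<t<\theta+\lambda\pi\},\qquad J:=\{e^{it}:\theta<t<\theta+\lambda\beta\},
\]
and $\Gamma:=\partial\Sigma\setminus J$. Then there is a probability measure $\omega_s$ with support $\Gamma$, independent of $\rho$, such that
\begin{equation}\label{inv}
 W(\theta+\lambda s)=\lambda\int_0^\beta K_s^\beta(t)\,v(\theta+\lambda t)\,dt+\int_\Gamma W\,d\omega_s .
\end{equation}
Consequently,
\begin{equation}\label{LB}
 \pi E(\rho)\ge\lambda\int_0^\beta K_s^\beta(t)\,v(\theta+\lambda t)\,dt,
\end{equation}
and equality in \eqref{LB} requires $W$ to be constant on $\Gamma$.
\end{lem}

\begin{proof}
Consider the maps
\[
 \tilde z=(e^{-i\theta}z)^{1/\lambda},\qquad X=i\,\frac{1-\tilde z}{1+\tilde z},\qquad Y=\Big(\frac{X^2}{1-X^2\cot^2\frac\beta2}\Big)^{1/2}.
\]
They send $\Sigma$ conformally onto $B^+$, then onto the first quadrant, and then onto the first quadrant again. Under $Y$, the arc $J$ becomes the positive real axis, with $Y(e^{i(\theta+\lambda t)})=\eta(t)$, and $\Gamma$ becomes $i[0,\infty]$. Let
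\[
 G:=\frac1\pi\log\Big|\frac{Y+\eta(s)}{Y-\eta(s)}\Big|,\qquad z_s:=e^{i(\theta+\lambda s)} .
\]
Then $G$ is harmonic in $\Sigma$ and vanishes on $\Gamma$. On $J\setminus\{z_s\}$ its outer normal derivative $\partial_nG$ vanishes, and $G(e^{i(\theta+\lambda t)})=2K_s^\beta(t)$. Near $z_s$, the function $G+\frac1\pi\log|z-z_s|$ is smooth. In the coordinate $Y=iy$, the measure $\omega_s:=-\partial_nG\,|dz|$ on $\Gamma$ reads
\begin{equation}\label{omega}
 d\omega_s=\frac2\pi\,\frac{\eta(s)}{\eta(s)^2+y^2}\,dy,\qquad 0<y<\infty,
\end{equation}
and thus it is a probability measure with support $\Gamma$.

For $r<1$, the function $W_r(z):=W(rz)$ is harmonic in a neighbourhood of $\overline\Sigma$. We apply Green's identity to $W_r$ and $G$ on $\Sigma$, after removing small discs around $z_s$, the corners of $\Sigma$ and the endpoints of $J$. At distance $\varepsilon$ from a corner or an endpoint, $G$ is bounded and $|\nabla G|=O(\varepsilon^{-1/2})$, so these discs do not contribute in the limit. The disc around $z_s$ contributes $W_r(z_s)$. Hence
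\[
 W_r(z_s)=\int_JG\,\partial_nW_r\,|dz|+\int_\Gamma W_r\,d\omega_s .
\]
Letting $r\uparrow1$, we obtain \eqref{inv} from Lemma \ref{l:W}(ii) and dominated convergence. The remaining statements follow from Lemma \ref{l:W}(iii), since $\overline\Sigma\subset\overline{B^+}$.
\end{proof}

For $\rho=\delta_0$ we have $W(t)=\Cl(t)$ and $v(t)=\pi-t$. Taking $\theta=0$, $\lambda=1$ and $\beta=\pi$ in \eqref{inv}, we find
\begin{equation}\label{Cl}
 \int_0^\pi K_s^\pi(t)\,(\pi-t)\,dt=\Cl(s).
\end{equation}

\section{The solution of the integral equation}
\label{s:orho}

In this section we study $\orho_\gamma$. We denote its potential by $\oh$, and the corresponding functions in \eqref{vW} by $\ov$ and $\oW$.

\subsection{The potential of $\orho_\gamma$}

\begin{prop}[Explicit solution]\label{p:expl}
Let $0<\gamma<1$. Then $\orho_\gamma$ is a probability measure which satisfies \eqref{IE}, and
\begin{equation}\label{oh}
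 \oh(t)=\gamma\artanh\frac{\sqrt{b^2-\tan^2\frac t2}}b-\artanh\frac{\sqrt{b^2-\tan^2\frac t2}}c\qquad\text{for }0<|t|<t_2 .
\end{equation}
Moreover, \eqref{e} holds.
\end{prop}

\begin{proof}
For $z\in B$, let $y:=(1-z)/(1+z)$, which has positive real part, and let $Q:=\sqrt{y^2+b^2}$ be the principal root. Since $\arg Q$ lies between $0$ and $\arg y$, the numbers $Q$, $Q/y$ and $y/Q$ have positive real part. We set
\[
 \Phi(z):=\log(c+Q)-\log(1+y)-\gamma\big[\log(b+Q)-\log y\big].
\]
At $z=0$ we have $y=1$ and $Q=c$, and thus $\Phi(0)=\log\cosh\tau-\gamma\tau=0$. Using $2z\,dy/dz=-(1-y^2)$, $1-y^2=c^2-Q^2$ and $b^2(1-y^2)=Q^2-c^2y^2$, we compute
\[
 \Psi(z):=1-2z\Phi'(z)=\frac{cy}Q+\frac{\gamma b(1-y^2)}{yQ}=\frac\gamma b\,\frac Qy+\Big(1-\frac{\gamma c}b\Big)\frac{cy}Q .
\]
As $\gamma<b/c$, we have $\Re\Psi>0$. Let $\rho\in\PT$ be the measure given by Proposition \ref{p:Her}.

The function $\Psi$ extends continuously to $e^{it}$ for $t\ne0,\pm t_2$, where $y=-i\tan\frac t2$. There, $Q/y$ is purely imaginary if $|t|<t_2$, and equals $q(t)$ if $t_2<|t|\le\pi$. Near $z=1$ we have $\Psi\sim\gamma/y$, so that $\rho(\{0\})=\gamma$. At $e^{\pm it_2}$, $\Psi$ has inverse square root singularities, which carry no atom. Hence $\rho=\orho_\gamma$.

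Integrating the representation of $\Psi$ and using $\Phi(0)=0$, we get $\Phi(z)=\int\log(1-ze^{-is})\,d\orho_\gamma(s)$. Thus $-\Re\Phi$ is the Poisson integral of $\oh$, and $\oh=-\Re\Phi$ a.e.\ on the circle. On $S$, both $y$ and $Q$ are purely imaginary. Hence $|c+Q|=|1+y|$ and $|b+Q|=|y|$, which gives \eqref{IE}. For $0<|t|<t_2$, $Q$ is positive, $|1+y|^2=c^2-Q^2$ and $|y|^2=b^2-Q^2$, which gives \eqref{oh}. Finally, \eqref{e} follows from \eqref{Epm} by substituting $\tan\frac t2=bx$.
\end{proof}

\begin{lem}[Sign pattern]\label{l:sign}
Let $0<\gamma\le1$, and set $t_2:=\pi$ if $\gamma=1$. There is a $t_1\in(0,t_2)$ such that $\oh>0$ on $(0,t_1)$ and $\oh<0$ on $(t_1,t_2)$. Moreover, $\oW>0$ in $B^+$, $\oW(t)=0$ for $t_2\le t\le\pi$, and
\begin{equation}\label{eK}
 \pi e(\gamma)=\max_{\overline{B^+}}\oW=\oW(t_1)=\int_0^{t_2}K^{t_2}_{t_1}(t)\,(\pi\gamma-t)\,dt .
\end{equation}
\end{lem}

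\begin{proof}
If $\gamma=1$, then $\oh=V$ and $t_1=\pi/3$. Let $\gamma<1$. Since $(0,t_2)$ is a gap of the support, $\oh$ is strictly convex there by \eqref{convex}. By \eqref{oh}, it tends to $+\infty$ at $0$ and to $0$ at $t_2$. By \eqref{IE}, its integral over $(0,t_2)$ is zero, so it takes negative values. These facts give the sign pattern.

In both cases $\oW(t)$ increases from $0$ on $(0,t_1)$, decreases to $0$ on $(t_1,t_2)$, and vanishes on $[t_2,\pi]$. Hence $\oW>0$ in $B^+$, and the first two equalities in \eqref{eK} hold. The third one is \eqref{inv} with $\theta=0$, $\lambda=1$, $\beta=t_2$ and $s=t_1$, because $\oW=0$ on $\Gamma$ and $\ov(t)=\pi\gamma-t$ on $(0,t_2)$.
\end{proof}

\subsection{Dependence on $\gamma$}

\begin{lem}[Monotonicity]\label{l:mono}
The function $e(\gamma)/\gamma^2$ is strictly decreasing on $(0,1]$. It equals $c_1$ at $\gamma=1$ and tends to $c_0$ as $\gamma\downarrow0$.
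\end{lem}

\begin{proof}
Let $0<\gamma<\gamma'\le1$, and let $t_1'$ and $t_2'$ be the points which belong to $\gamma'$. We apply \eqref{inv} to $\orho_\gamma$ with $\theta=0$, $\lambda=\gamma/\gamma'$, $\beta=t_2'$ and $s=t_1'$. We have $\ov(\lambda t)\ge\pi\gamma-\lambda t=\lambda(\pi\gamma'-t)$. Since $\lambda<1$, the set $\Gamma$ meets $B^+$, and thus $\int_\Gamma\oW\,d\omega_s>0$. Using \eqref{eK} for $\gamma$ and for $\gamma'$, we obtain
\[
 \pi e(\gamma)\ge\oW(\lambda t_1')>\lambda^2\int_0^{t_2'}K^{t_2'}_{t_1'}(t)\,(\pi\gamma'-t)\,dt=\lambda^2\pi e(\gamma').
\]
This proves the monotonicity. By \eqref{eK}, $e(1)=\Cl(\pi/3)/\pi=c_1$.

As $\gamma\downarrow0$, we have $\tau\to0$, $c\to1$ and $b/\gamma\to2$. Write $w=\sqrt{1-x^2}$. The function $\artanh w$ is integrable in $x$, and dominated convergence in \eqref{e} gives
\[
 \frac{e(\gamma)}{\gamma^2}\to\frac4\pi\int_0^1(\artanh w-2w)_+\,dx .
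\]
The function $\artanh w-2w$ is positive precisely for $x<\sqrt{1-w_0^2}$, and $x(\artanh w-w)$ is a primitive of it. Hence the limit is $c_0$.
\end{proof}

\begin{lem}[Position of the sign change]\label{l:t1}
For $0<\gamma<1$ it holds that $t_1\ge\pi\gamma/3$.
\end{lem}

\begin{proof}
For $t_2<t<\pi$ we have $\oW(re^{it})\ge0=\oW(e^{it})$. By Lemma \ref{l:W}(ii), $\ov\le0$ a.e.\ on $(t_2,\pi)$. Since $\ov(t)\ge\pi\gamma-t$, it follows that $\pi\gamma\le t_2$. Hence $\ov(\gamma t)=\gamma(\pi-t)$ for $0<t<\pi$. Then \eqref{inv} with $\theta=0$, $\lambda=\gamma$ and $\beta=\pi$, together with \eqref{Cl}, yields
\[
 \oW(\gamma s)=\gamma^2\Cl(s)+\int_\Gamma\oW\,d\omega_s .
\]
In \eqref{omega} we now have $\eta(s)=\tan\frac s2$. The range $y<1$ corresponds to the radius $[0,1]$, on which $\oW=0$. For $y>1$, the density in \eqref{omega} is increasing in $s\in(0,\frac\pi2)$. As $\oW\ge0$ on $\Gamma$, the integral above is non-decreasing in $s\in(0,\frac\pi2)$. Since $\Cl$ is strictly increasing on $(0,\frac\pi3)$, we conclude that $\oW$ is strictly increasing on $(0,\pi\gamma/3)$.
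\end{proof}

\section{Proof of Theorem \ref{t:E}}
\label{s:pf}

The main part of the proof is the following lemma on even measures. The general case is reduced to it afterwards.

\begin{lem}[Even measures]\label{l:even}
Let $\rho\in\PT$ be even with $D(\rho)=\gamma\in(0,1)$, and assume that the maximum in \eqref{D} is attained at $I=[-\alpha,\alpha]$ for some $\alpha\ge0$. Then $E(\rho)\ge e(\gamma)$, with equality only if $\rho=\orho_\gamma$.
\end{lem}

\begin{proof}
Set $\ell:=\pi\gamma$. By assumption, $\ell+\alpha=\pi\rho(I)\le\pi$. From $\rho\ge0$ and $D(\rho)=\gamma$ we obtain
\begin{equation}\label{vb}
 v(t)\ge\ell+\alpha-t\quad\text{for }\alpha<t<\pi,\qquad
 v(t)\ge\max\{-t,-\ell\}\quad\text{for }0<t<\pi .
\end{equation}

\textit{Step 1: short arcs, $\alpha\le\ell/10$}. Let $K:=K^{t_2}_{t_1}$. By \eqref{vb},
\[
 v(t)\ge(\ell-t)+\alpha-(\ell+\alpha)\mathbf 1_{(0,\alpha]}(t).
\]
We insert this in \eqref{LB} with $\theta=0$, $\lambda=1$, $\beta=t_2$ and $s=t_1$, and use \eqref{eK}. This gives
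\[
 \pi E(\rho)\ge\pi e(\gamma)+\alpha\int_0^{t_2}K-(\ell+\alpha)\int_0^\alpha K .
\]
By Lemma \ref{l:t1}, $t_1\ge\ell/3>\alpha$. By \eqref{Kconv}, $K(\alpha t/t_1)\le(\alpha/t_1)K(t)$ for $0<t<t_1$. Hence
\[
 (\ell+\alpha)\int_0^\alpha K\le\frac{(\ell+\alpha)\alpha^2}{t_1^2}\int_0^{t_1}K\le\frac{99}{100}\,\alpha\int_0^{t_2}K .
\]
We conclude that $E(\rho)\ge e(\gamma)$, with strict inequality if $\alpha>0$.
\smallskip

\textit{Step 2: long arcs, $\alpha>\ell/10$}. We use \eqref{LB} with
\[
 \theta=\alpha-\frac\ell{10},\qquad\lambda=\frac{11}{10}\gamma,\qquad\beta=\pi,\qquad s=\frac\pi3 .
\]
This choice is admissible, because $\theta>0$ and $\theta+\lambda\pi=\alpha+\ell\le\pi$. If $t>\pi/11$, then $\theta+\lambda t>\alpha$, and \eqref{vb} gives $v(\theta+\lambda t)\ge\lambda(\pi-t)$. If $t\le\pi/11$, then \eqref{vb} and $21\pi/11<6$ give
\[
 v(\theta+\lambda t)\ge-\ell=-\frac{10\pi}{11}\lambda\ge\lambda(\pi-t-6).
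\]
Therefore, by \eqref{Cl},
\[
 \pi E(\rho)\ge\lambda^2\Big(\Cl\big(\tfrac\pi3\big)-6\int_0^{\pi/11}K^\pi_{\pi/3}\Big).
\]
By \eqref{Kconv}, the last integral is at most $\frac\pi{22}K^\pi_{\pi/3}(\frac\pi{11})=\frac1{22}\artanh(\sqrt3\tan\frac\pi{22})$. In Appendix \ref{app} we check that
\begin{equation}\label{num}
 1.21\Big(\Cl\big(\tfrac\pi3\big)-\tfrac3{11}\artanh\big(\sqrt3\tan\tfrac\pi{22}\big)\Big)>1.14>\pi c_0 .
\end{equation}
Together with Lemma \ref{l:mono}, this yields $E(\rho)>c_0\gamma^2>e(\gamma)$.
\smallskip

\textit{Step 3: the case of equality}. Let $E(\rho)=e(\gamma)$. By Steps 1 and 2, $\alpha=0$, and the inequalities used in Step 1 are equalities. Hence $v=\ov$ a.e.\ on $(0,t_2)$, and $W$ is constant on $\Gamma$. Since $\Gamma$ contains the real diameter, $W=0=\oW$ on $\Gamma$. Then \eqref{inv}, with arbitrary $s\in(0,t_2)$, shows that $W=\oW$ on $J$ too. Thus $\rho$ and $\orho_\gamma$ have the same Fourier coefficients.
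\end{proof}

\begin{proof}[Proof of Theorem \ref{t:E}]
Formula \eqref{e} and the statements on $e(\gamma)/\gamma^2$ are contained in Proposition \ref{p:expl} and Lemma \ref{l:mono}. If $D(\rho)=1$, then $\rho$ is a Dirac mass, which settles the case $\gamma=1$. Let $\gamma<1$.
\smallskip

\textit{Step 1: minimality}. Let $D(\rho)=\gamma$. After a rotation, the maximum in \eqref{D} is attained at some $I=[-\alpha,\alpha]$. The even measure $\rho^*:=\frac12(\rho+\check\rho)$ satisfies $\rho^*(I)=\rho(I)$. By convexity, $D(\rho^*)=\gamma$ and $E(\rho^*)\le E(\rho)$. Lemma \ref{l:even} then gives $E(\rho)\ge e(\gamma)$.

If $D(\rho)>\gamma$, then \eqref{mix} with $a=\gamma/D(\rho)$ yields $E(\rho)\ge e(\gamma)/a>e(\gamma)$. Since $D(\orho_\gamma)\ge\orho_\gamma(\{0\})=\gamma$, it follows that $\orho_\gamma$ is a minimiser, that all minimisers have discrepancy $\gamma$, and that $e$ is strictly increasing.
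\smallskip

\textit{Step 2: uniqueness}. Let $\rho$ be a minimiser, rotated as in Step 1. By Lemma \ref{l:even}, $\rho^*=\orho_\gamma$. Hence $\rho(\{0\})=\gamma$ and $0\le\rho\le2\orho_\gamma$. Consequently, $\nu:=\rho-\orho_\gamma$ has mass zero, is supported in $S$, and has a density in $L^{3/2}$.

From $E(\rho)=E(\rho^*)$ we obtain $|h_\rho|+|h_{\check\rho}|=2|\oh|$ a.e. By \eqref{IE}, $h_\rho=0$ a.e.\ on $S$, and so $V*\nu=0$ a.e.\ on $S$. Since the Abel means of $V$ converge to $V$ in $L^3$, we get
\[
 0=\int_\T(V*\nu)\,d\nu=\sum_{k=1}^\infty\frac1k\Big|\int_\T e^{iks}\,d\nu(s)\Big|^2 .
\]
Thus $\nu=0$.
\end{proof}

\section{The extended version of Theorem \ref{t:F}: statement and proof}
\label{s:F}

\subsection{Statement}

For $\rho\in\PT$ which consists of exactly $n$ atoms, we set $g(z):=zf_\rho(z)$. This is a rational function of degree $n$ with $g(0)=0$ and $g(\infty)=1$. For $\xi\in\C\setminus\{1\}$, let $z_1(\xi),\dots,z_n(\xi)$ be the solutions of $g(z)=\xi$, repeated according to multiplicity.

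\begin{thm}[The minimiser in Case 2]\label{t:F:ext}
Let $\rho\in\mathcal P_N$, $0<r<1$ and $0<p<\infty$. Then
\begin{equation}\label{means}
 \int_\T|f_\rho(re^{it})|^p\,dm(t)\ge\int_\T|f_{\rho_N}(re^{it})|^p\,dm(t),
\end{equation}
with equality if and only if $\rho$ is a rotation of $\rho_N$. If $\rho$ has exactly $N$ atoms, then
\begin{equation}\label{deficit}
 F(\rho)-F(\rho_N)=\int_{\Re\xi<\frac12}\bigg(\sum_{j=1}^N|z_j(\xi)|-N\prod_{j=1}^N|z_j(\xi)|^{1/N}\bigg)\frac{dA(\xi)}{|\xi|}.
\end{equation}
\end{thm}

Since $F$ is finite on $\mathcal P_N$, Theorem \ref{t:F} follows by integrating \eqref{means} with $p=1$ against $r\,dr$.

\subsection{Proof of Theorem \ref{t:F:ext}}

We first locate the points $z_j(\xi)$.

\begin{lem}[Location of the roots]\label{l:roots}
If $\Re\xi<\frac12$, then all $z_j(\xi)$ lie in $B$, and
\begin{equation}\label{prod}
 \prod_{j=1}^n|z_j(\xi)|=\Big|\frac\xi{1-\xi}\Big| .
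\end{equation}
If $\Re\xi\ge\frac12$, then $g$ does not take the value $\xi$ in $B$.
\end{lem}

\begin{proof}
Away from the atoms, $g(e^{it})=\frac12+ih_\rho'(t)$. By \eqref{convex}, $h_\rho'$ increases from $-\infty$ to $+\infty$ on each of the $n$ gaps. Hence $g$ takes every value on the line $\Re\xi=\frac12$ at $n$ points of the circle and, having degree $n$, nowhere else. Since $g(0)=0$ and $g(\infty)=1$, it follows that $\Re g<\frac12$ in $B$ and $\Re g>\frac12$ outside $\overline B$. This proves the statements on the location.

Next, write $g=A/P$, where $P$ is the monic polynomial whose zeros are the $n$ atoms. Then $A$ is monic of degree $n$, $A(0)=0$ and $|P(0)|=1$. The polynomial $A-\xi P$ has leading coefficient $1-\xi$ and constant coefficient $-\xi P(0)$, which gives \eqref{prod}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:F:ext}]
Let $\rho$ have $n\le N$ atoms. For $\xi\neq0$ with $\Re\xi<\frac12$ we set
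\[
 L_\rho(r,\xi):=\sum_{j=1}^n\log^+\frac r{|z_j(\xi)|},
\]
and we set $L_\rho(r,\xi):=0$ if $\Re\xi\ge\frac12$.
\smallskip

\textit{Step 1: a formula for the means}. By Lemma \ref{l:roots} and Proposition \ref{p:Jen}, applied to $1-g/\xi$,
\[
 L_\rho(r,\xi)=\int_\T\log\Big|1-\frac{g(re^{it})}\xi\Big|\,dm(t)\qquad\text{for all }\xi\ne0 .
\]
We average over the circle $|\xi|=\sigma$. The integrand is bounded from above, so we may exchange the integrals, and we obtain
\[
 \int_\T L_\rho(r,\sigma e^{i\phi})\,dm(\phi)=\int_\T\log^+\frac{|g(re^{it})|}\sigma\,dm(t).
\]
Since $a^p=p^2\int_0^\infty\sigma^{p-1}\log^+(a/\sigma)\,d\sigma$ for $a\ge0$, it follows that
\begin{equation}\label{Lp}
 r^p\int_\T|f_\rho(re^{it})|^p\,dm(t)=\frac{p^2}{2\pi}\int_{\Re\xi<\frac12}L_\rho(r,\xi)\,|\xi|^{p-2}\,dA(\xi).
\end{equation}

\textit{Step 2: proof of \eqref{means}}. By the subadditivity of the positive part, \eqref{prod} and $r^n\ge r^N$,
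\begin{equation}\label{Lineq}
 L_\rho(r,\xi)\ge\log^+\Big(r^N\Big|\frac{1-\xi}\xi\Big|\Big)=L_{\rho_N}(r,\xi).
\end{equation}
The last equality holds because, for $\rho_N$, the equation $g=\xi$ reads $z^N=\xi/(\xi-1)$. Inserting \eqref{Lineq} in \eqref{Lp} proves \eqref{means}.
\smallskip

\textit{Step 3: the case of equality}. Rotations of $\rho_N$ clearly give equality. Conversely, assume equality in \eqref{means}. Then \eqref{Lineq} is an equality for a.e.\ $\xi$ with $\Re\xi<\frac12$, and by the continuity of the roots for all such $\xi\ne0$. Take any $\xi$ with $|\xi/(1-\xi)|=r^N$. Then $L_\rho(r,\xi)=0$, so that $|z_j(\xi)|\ge r$ for all $j$. By \eqref{prod}, $r^N\ge r^n$. Hence $n=N$ and $|z_j(\xi)|=r$ for all $j$.

The function $\zeta:=g/(g-1)$ is holomorphic in a neighbourhood of $\overline B$, and $|\zeta|=1$ on $\partial B$. We have just shown that $\{|\zeta|=r^N\}$ is an infinite subset of the circle $|z|=r$. As $|\zeta|^2$ is real analytic, it is the whole circle. By connectedness, $|\zeta|>r^N$ on the annulus $r<|z|<1$. Thus $\log|\zeta(z)/z^N|$ is harmonic on this annulus and vanishes on its boundary. It follows that $\zeta=az^N$ with $|a|=1$, and $g=az^N/(az^N-1)$. The poles and residues of $g$ show that $\rho$ is a rotation of $\rho_N$.
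\smallskip

\textit{Step 4: proof of \eqref{deficit}}. We integrate \eqref{Lp} with $p=1$ over $r\in(0,1)$. Since $\int_0^1\log^+(r/a)\,dr=a-1-\log a$ for $0<a<1$, Lemma \ref{l:roots} gives
\[
 F(\rho)=\int_{\Re\xi<\frac12}\bigg(\sum_{j=1}^N|z_j(\xi)|-N-\log\Big|\frac\xi{1-\xi}\Big|\bigg)\frac{dA(\xi)}{|\xi|}.
\]
For $\rho_N$ the sum equals $N|\xi/(1-\xi)|^{1/N}$. Subtracting the two identities and using \eqref{prod}, we obtain \eqref{deficit}.
\end{proof}

\section{Applications of Theorem \ref{t:E} and Theorem \ref{t:F:ext}}
\label{s:appl}

\subsection{The Erd\H os--Tur\'an inequality}

The following corollary answers (A1) and (A2).

\begin{cor}\label{c:ET}
Let $P$ be a polynomial of degree $N\ge1$ with $P(0)\ne0$.
\begin{enumerate}[label=(\roman*)]
 \item It holds that $\mathcal H(P)/N\ge e\big(\mathcal D(P)/N\big)$. For every $\gamma\in(0,1]$ there are polynomials $P_N$ of degree $N$ with $\mathcal D(P_N)/N\to\gamma$ and $\mathcal H(P_N)/N\to e(\gamma)$.
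 \item Inequality \eqref{ET} holds with $C=c_1^{-1/2}=1.7593\ldots$, with equality if and only if $P=a(z-z_0)^N$ with $|z_0|=1$.
 \item As $\mathcal H(P)/N\to0$, \eqref{ET} holds with $C=c_0^{-1/2}+o(1)$. The constant $c_0^{-1/2}=1.6864\ldots$ cannot be lowered.
\end{enumerate}
\end{cor}

\begin{proof}
Let $r_je^{is_j}$ be the zeros of $P$. Following Schur, we write
\begin{equation}\label{Schur}
 \frac{|P(e^{it})|^2}{|a_0a_N|}=\prod_{j=1}^N\Big(|e^{it}-e^{is_j}|^2+\frac{(1-r_j)^2}{r_j}\Big)\ge\exp\big(-2Nh_{\rho_P}(t)\big).
\end{equation}
By \eqref{Epm}, $\mathcal H(P)\ge NE(\rho_P)$. Since $h_{\rho_P}<0$ on a set of positive measure, equality holds if and only if all $r_j=1$. The inequalities in (i) and (ii) now follow from Theorem \ref{t:E}. As $e(\gamma)>c_1\gamma^2$ for $\gamma<1$, equality in (ii) holds precisely when $\rho_P$ is a Dirac mass and all $r_j=1$.

For the second part of (i), we choose $P_N$ with all zeros on the circle such that $\rho_{P_N}\to\orho_\gamma$ weakly and $\rho_{P_N}(\{0\})\ge\gamma$. Then $\mathcal H(P_N)/N=E(\rho_{P_N})\to e(\gamma)$. Moreover, $D(\rho_{P_N})\ge\gamma$ and $e(D(\rho_{P_N}))\le E(\rho_{P_N})$. Since $e$ is strictly increasing, $D(\rho_{P_N})\to\gamma$.

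Finally, if $\mathcal H(P)/N\to0$, then $\mathcal D(P)/N\to0$ by (ii). Hence (iii) follows from both parts of (i) and $e(\gamma)/\gamma^2\to c_0$.
\end{proof}

\subsection{Chui's conjecture}

The next corollary answers (A3). It also shows that the best constant in Newman's inequality is $4$.

\begin{cor}\label{c:Chui}
For all $z_1,\dots,z_N\in\partial B$,
\[
 \int_B\Big|\sum_{k=1}^N\frac1{z-z_k}\Big|\,dA\ge\int_B\Big|\frac{Nz^{N-1}}{z^N-1}\Big|\,dA
 =2\pi\sum_{k=0}^\infty\binom{2k}k^2\frac{16^{-k}}{2k+1+1/N}\ge4 .
\]
The first inequality is an equality if and only if the points are equally spaced, and the second one if and only if $N=1$.
\end{cor}

\begin{proof}
The first inequality is Theorem \ref{t:F} for the empirical measure of the points. The series follows from Parseval's identity, applied on each circle $|z|=r$ to
\[
 (1-z^N)^{-1/2}=\sum_{k=0}^\infty\binom{2k}k4^{-k}z^{kN}.
\]
It is strictly increasing in $N$. For $N=1$, polar coordinates centred at $z=1$ give the value $\int_{-\pi/2}^{\pi/2}2\cos\phi\,d\phi=4$.
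\end{proof}

By integrating \eqref{means} in $r$, we find in the same way that equally spaced points minimise $\int_B|\sum_k(z-z_k)^{-1}|^p\,\kappa(|z|)\,dA$ for every $p>0$ and every measurable weight $\kappa\ge0$. This extends the minimality result of \cite{ABF} to all exponents and all radial weights.

\appendix

\section{Verification of \eqref{num}}
\label{app}

We have $\Cl(\pi/3)=1.01494\ldots$. From $\tan\frac\pi{22}<0.144$ we get $\sqrt3\tan\frac\pi{22}<\frac14$, and $\artanh\frac14=\frac12\log\frac53<0.256$. Hence the left-hand side of \eqref{num} exceeds
\[
 1.21\,(1.0149-0.07)>1.143 .
\]

Next, $\artanh0.955<\frac12\log44<1.9<2\cdot0.955$, and thus $w_0>0.955$. Since $w\sqrt{1-w^2}$ is decreasing for $w>1/\sqrt2$,
\[
 \pi c_0<4\cdot0.955\cdot\sqrt{1-0.955^2}<4\cdot0.955\cdot0.297<1.135 .
\]

\end{document}
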